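\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\Z{\mathbb Z}\def\bP{\mathbf P}\def\bm{\mathbf m}
\def\cT{\mathcal T}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\sP{\mathsf P}\def\sQ{\mathsf Q}\def\sa{\mathsf a}
\def\eps{\epsilon}\def\La{\Lambda}\def\ls{\ell_\star}\def\lra{\leftrightarrow}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}

\title{The near-critical phase diagram of the\\ two-dimensional random field Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the correlation length of the two-dimensional random field Ising model depends jointly on the temperature $T$ and on the strength $\eps$ of the Gaussian field. Up to constant factors, it equals $\min\{(T-T_c)^{-1},\eps^{-8/7}\}$ for $T\ge T_c$, and
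\[
\min\{(T_c-T)^{-1},\eps^{-8/7}\}\cdot\exp\big(\Theta((T_c-T)^{7/6}\eps^{-4/3})\big)\qquad\text{for }T\le T_c .
\]
Below this length the boundary influence is essentially that of the pure model, and above it the boundary influence decays exponentially. All constants are uniform as $T\to T_c$ and $\eps\to0$. This describes the whole crossover between the critical length $\eps^{-8/7}$ and the low temperature length $e^{\Theta(\eps^{-4/3})}$.
\end{abstract}

\section{Introduction}

Let $\La_N=[-N,N]^2\cap\Z^2$ and let $o$ be the origin. Given $\beta=1/T$, a finite set $V\subset\Z^2$, a field $g\in\mathbb R^V$ and a boundary condition $\xi\in\{-1,1\}^{V^c}$, the Ising measure is
\[
\mu^\xi_{V,g}(\sigma)\propto\exp\Big(\beta\sum_{uv\text{ meeting }V}\sigma_u\sigma_v+\sum_{v\in V}g_v\sigma_v\Big),\qquad \sigma=\xi\text{ on }V^c,
\]
with expectation $\langle\cdot\rangle^\xi_{V,g}$. The random field Ising model (RFIM) is the case $g=\beta\eps h$, where the $h_v$ are independent standard Gaussian variables under $\P$. We study the \textbf{boundary influence}
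\[
m(T,N,\eps)=\E\,\bm_{\beta\eps h}(o;\La_N),\qquad\text{where }\ \bm_g(v;V)=\tfrac12\big(\langle\sigma_v\rangle^+_{V,g}-\langle\sigma_v\rangle^-_{V,g}\big).
\]

Ding, Huang and Xia \cite{DHX} showed that the correlation length has order $\eps^{-8/7}$ at the critical temperature $T_c$ of the pure model, and order $e^{\Theta(\eps^{-4/3})}$ at each fixed $T<T_c$. The constants in the second statement depend on $T$ in an unspecified way, and that statement concerns only the scale at which $m$ drops by a constant factor. We connect the two regimes, and we prove exponential decay at the same scale. Put
\[
L=|T-T_c|^{-1},\qquad \ls=\min\{L,\eps^{-8/7}\},\qquad Y=\max\{1,(T_c-T)_+^{7/6}\,\eps^{-4/3}\},
\]
and fix a compact interval $I\subset(0,\infty)$ with $T_c$ in its interior.

\begin{thm}\label{thm1}
There exist $\eps_0,c,C>0$ such that for all $T\in I$, $0<\eps\le\eps_0$ and $N\ge1$,
\[
c\,(N\wedge\ls)^{-1/8}\exp\Big(-\frac{CN}{\ls}\Big)\le m(T,N,\eps)\le C\,(N\wedge\ls)^{-1/8}\exp\Big(-\frac{N}{\ls e^{CY}}\Big).
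\]
\end{thm}

\begin{thm}\label{thm2}
For every $\theta\in(0,1)$ there exists $c>0$ such that for all $T\in I$, $0<\eps\le\eps_0$ and $1\le N\le c\,\ls e^{cY}$,
\[
(1-\theta)\,m(T,N,0)\le m(T,N,\eps)\le m(T,N,0).
\]
\end{thm}

Consider the correlation length of \cite{DHX}, and a second length that governs exponential decay:
\begin{align*}
\psi_\star&=\min\{N:\ m(T,N,\eps)\le m(T,N,0)/2\},\\
\psi_{\exp}&=\inf\{R\ge1:\ m(T,N,\eps)\le2\,m(T,N,0)\,e^{-N/R}\text{ for all }N\ge1\}.
\end{align*}

\begin{cor}\label{cor}
There exist $c,C>0$ such that for all $T\in I$ with $T\le T_c$ and all $0<\eps\le\eps_0$, both $\psi_\star$ and $\psi_{\exp}$ lie between $c\,\ls e^{cY}$ and $\ls e^{CY}$.
\end{cor}

The phase diagram thus has three regions.
\begin{itemize}
\item If $T-T_c\gg\eps^{8/7}$, the decay rate has the same order $T-T_c$ as in the pure model.
\item If $|T-T_c|=O(\eps^{8/7})$, then $m(T,N,\eps)\asymp\eps^{1/7}e^{-\Theta(\eps^{8/7}N)}$ for $N\ge\eps^{-8/7}$.
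\item If $T_c-T\gg\eps^{8/7}$, then $\log(\psi/L)\asymp(T_c-T)^{7/6}\eps^{-4/3}$ for both lengths $\psi$.
\end{itemize}
The variable $Y$ has a simple meaning. A box of side $L$ acts as one spin of size $L^{15/8}$, coupled to its neighbours with strength of order one. It feels a random field of size $\eps L^{7/8}$, and $Y=(\eps L^{7/8})^{-4/3}$ in the third region.

We point out one limitation. For the purely asymptotic length $(\liminf_N-\frac1N\log m)^{-1}$, Theorem~\ref{thm1} gives the bounds $c\ls$ and $\ls e^{CY}$. They match in the first two regions. In the third region we prove the lower bound $\ls e^{cY}$ only for $\psi_\star$ and $\psi_{\exp}$.

\subsection{Previous works}
Imry and Ma \cite{IM} predicted, and Aizenman and Wehr \cite{AW} proved, that $m\to0$ for every $\eps>0$. Polynomial decay is due to Aizenman and Peled \cite{AP}, and exponential decay to Ding and Xia \cite{DX} and to Aizenman, Harel and Peled \cite{AHP}. Ding and Wirth \cite{DW} discovered the scale $e^{\Theta(\eps^{-4/3})}$ for the threshold length. Their lower bound was extended from $T=0$ to small $T$ in \cite{DZ} and to all $T<T_c$ in \cite{DHX}; see also \cite{SS} for the random-bond Potts model. For the length governing exponential decay at $T<T_c$, the best bound in the literature is $\exp(\exp(O(\eps^{-2})))$, due to Bar-Nir \cite{BN}. Ding and Wirth asked whether it can be replaced by $e^{O(\eps^{-4/3})}$, and more broadly how the decay depends on the pair $(T,\eps)$ \cite[Remarks 1.3 and 1.5]{DW}.

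At $T=T_c$, the scale $\eps^{-8/7}$ appears in the continuum limit of Bowditch and Sun \cite{BS}, and the case $T=T_c$ of Theorems~\ref{thm1} and~\ref{thm2} is due to \cite{DHX}. Further results at $T_c$ are in \cite{HHX,HPX}. That $\eps^2|T-T_c|^{-7/4}$ is the natural scaling variable is a classical prediction \cite{FA}.

\subsection{Proof ingredients}
\begin{itemize}
\item Below the scale $\ls$ we control the disorder by Gaussian interpolation and the inequality of Ding, Song and Sun \cite{DSS}. This replaces the chaos expansions of \cite{BS,DHX}. As in \cite{DHX}, a Russo--Seymour--Welsh (RSW) estimate then shows that a typical box touched by disagreements contains many of them.
\item Above $\ls$ we compare the \emph{cost} of cutting the disagreement cluster with its \emph{mass}. As in \cite{DX,AHP}, following Aizenman and Burchard \cite{AB}, the ratio of cost to mass decreases when disagreement paths are tortuous. Each scale at which long dual paths are likely improves the ratio by a fixed factor.
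\item The main new step shows that the next such scale comes soon. If long dual paths are very rare over many scales, the mass is preserved, and a multiscale curve in the spirit of \cite{LS,DW} gives a contradiction. If they are rare but not negligible, we steer the cut through them. Dual paths of density $p$ lower the cost by a fraction $p^{3/4}$ and the mass only by a fraction $p$. The waiting times decrease geometrically, so their sum is $O(Y)$.
\item Theorem~\ref{thm2} follows from a Peierls argument that flips the disorder, as in \cite{DZ,DLX}. To make it uniform near $T_c$, we first remove the field around the contour.
\end{itemize}
Section~\ref{sec:outline} reduces Theorem~\ref{thm1} to statements proved in Sections~\ref{sec:rsw} and~\ref{sec:ingr}. Section~\ref{sec:peierls} proves Theorem~\ref{thm2}.

\section{Preliminaries}

\subsection{Notations}
We write $m(N)=m(T,N,\eps)$, $m_0(N)=m(T,N,0)$ and $\La_n(x)=x+\La_n$. Unless stated otherwise $g=\beta\eps h$. The letters $c,C,K$ denote positive constants that may change from line to line, with $K$ sufficiently large. They never depend on $T$, $\eps$ or the scales. Distances and diameters refer to the supremum norm $\|\cdot\|$, while $|\cdot|$ is Euclidean norm, length or cardinality. Paths need not be self-avoiding. A subset of $r\Z^2$ is $K$-connected if its points are joined inside it by steps of norm at most $Kr$.

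\begin{lem}\label{animal}
For all $\eta,K>0$ there is $\delta>0$ with the following property. Suppose that any $s$ sites of $\Z^2$ at mutual distances at least $K$ are all bad with probability at most $\delta^s$. Then, with probability at least $1-e^{-n}$, every $K$-connected set containing $o$ and having at least $n$ sites has at most a fraction $\eta$ of bad sites.
\end{lem}
\begin{proof}
There are at most $C^s$ ways to choose such a set of size $s$ together with a subset. A subset of size $\eta s$ is entirely bad with probability at most $\delta^{c\eta s}$. Sum over $s\ge n$.
\end{proof}

\subsection{The pure model near criticality}
We use the following facts, uniformly in $T\in I$. They combine the critical estimates of \cite{DHN}, the near-critical theory of \cite[Theorems 1.3, 1.4, 2.1 and Proposition 2.13]{DM}, and the exact formulas for the correlation length \cite{BD} and the spontaneous magnetization \cite{Yang}.
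\begin{itemize}
\item[(P1)] Fix $\sa\ge1$. For $1\le n\le\sa L$ we have $m_0(n)\asymp n^{-1/8}$, and the wired FK-Ising probability of crossing the annulus $\La_{2n}\setminus\La_n$ is at most $1-c$. The constants depend on $\sa$.
\item[(P2)] Let $T<T_c$. Then $m_0(n)\ge cL^{-1/8}$ for all $n$. For each $\delta>0$ there is $\sa$ such that for $n\ge\sa L$ and any FK boundary condition on $\La_{4n}$, a dual-open path of diameter at least $n$ meets $\La_n$ with probability at most $\delta$.
\item[(P3)] Let $T>T_c$. Then $m_0(n)\le CL^{-1/8}e^{-cn/L}$ for $n\ge L$.
\end{itemize}

\subsection{Disagreement percolation}
Let $\sigma\sim\mu^\xi_{V,g}$ and $\sigma'\sim\mu^{\xi'}_{V,g}$ be independent, and put $s=(\sigma+\sigma')/2$ and $d=(\sigma-\sigma')/2$. Open each edge $uv$ meeting $V$ with $d_u=d_v=1$ independently with probability $1-e^{-4\beta}$, and close the other edges meeting $V$. We denote the joint law by $\bP^{\xi/\xi'}_V$. This is the disagreement percolation of \cite{AHP}. A \emph{dual path} crosses only closed edges meeting $V$.

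The open edges form an increasing function of $\sigma$, $-\sigma'$ and independent uniform variables. Hence the FKG inequality holds. So does the following comparison of boundary conditions (CBC): for $W\subset V$, given the spins off $W$ and the edges not meeting $W$, the law of the edges meeting $W$ lies between $\bP^{-/+}_W$ and $\bP^{+/-}_W$ in the stochastic order. Given the outermost open circuit of an annulus and the configuration outside it, the law inside is $\bP^{+/-}$.

Suppose that $V^c$ is the union of two non-adjacent sets $\sP,\sQ$, and let $Z^{ab}$ be the partition function with sign $a$ on $\sP$ and sign $b$ on $\sQ$. The \textbf{surface tension} is $\cT(\sP,\sQ)=\log(Z^{++}Z^{--}/Z^{+-}Z^{-+})$. We have $\sigma_u\sigma_v+\sigma'_u\sigma'_v=2(s_us_v+d_ud_v)$. So, given $s$, the variables $d$ form a zero-field Ising model at inverse temperature $2\beta$, and the Edwards--Sokal coupling gives the identities of \cite{AHP}:
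\begin{equation}\label{rep}
\bm_g(v;V)=\bP^{+/-}_V(v\lra V^c),\qquad e^{-\cT(\sP,\sQ)}=\bP^{+/-}_V(\sP\not\lra\sQ).
\end{equation}
In particular $\bm_g(v;V)$ decreases as $V$ grows. All of this holds on subgraphs of $\Z^2$ as well.

\begin{lem}\label{explore}
Consider an exploration that only reveals edges having an endpoint already known to satisfy $d=1$. Given its outcome, the unrevealed configuration is a mixture of disagreement percolations on the graph with the revealed edges deleted. In each of them the two copies have the same field, and $d=1$ on the vertices found.
\end{lem}
\begin{proof}
A closed edge $uv$ with $d_u=1$ has weight $e^{-2\beta|d_v|}=e^{-2\beta}\cosh(J(\sigma_v+\sigma'_v))$, where $\cosh2J=e^{2\beta}$. This is an average of the weights of the fields $J$ and $-J$ at $v$, applied to both copies. An open edge has constant weight.
\end{proof}

\subsection{Bounds valid for every field}
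On any finite graph and for any field, \cite[Theorem 1.1 and Corollary 1.3]{DSS} state that
\begin{equation}\label{dss}
\bm_g(v;V)\le\bm_0(v;V),\qquad 0\le\Cov_{V,g}^\xi(\sigma_u,\sigma_v)\le\langle\sigma_u\sigma_v\rangle^{\rm free}_{V,0}.
\end{equation}
The next lemma follows the argument of \cite[Section 4.1]{DHX}.

\begin{lem}\label{barrier}
Let $n\le\sa L$. For every field and on every subgraph of $\Z^2$, we have $\cT(\La_n,\La_{2n}^c)\le C$ with $C=C(\sa)$. If $\dist(\sP,\sQ)\ge8n$, then
\[
\cT(\sP,\sQ)\le C\,|\{x\in n\Z^2:\ 3n\le\dist(x,\sP)\le5n\}|.
\]
\end{lem}
\begin{proof}
Contract $\La_n$ to one free spin with field $t$. Its mean under the outer condition $\pm$ is $\tanh(t+a^\pm)$, where $2(a^+-a^-)=\cT$. The maximum over $t$ of its boundary influence is $\tanh(\cT/4)$. By \eqref{dss} this is at most the zero-field influence, which is at most the wired FK crossing probability. Now use (P1).

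Every path from $\sP$ to $\sQ$ crosses $\La_{2n}(x)\setminus\La_n(x)$ for some $x$ in the displayed set, and these annuli avoid $\sP\cup\sQ$. The second claim follows from \eqref{rep}, CBC and FKG.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

\subsection{The base scale and the lower bound}
The next two results are proved in Section~\ref{sec:rsw}.

\begin{lem}\label{weak}
Let $n\le\sa L$ and $\chi=\eps n^{7/8}\le1$, and let $V\subset\La_n$ be a rectangle. With constants depending on $\sa$:
\begin{enumerate}
\item[(i)] If $g$ has independent centered Gaussian entries of variance at most $\beta^2\eps^2$, then for $0\le t\le c$ we have $\E\exp\big(tn^{-7/4}\sum_{v\in V}(\langle\sigma_v\rangle^\pm_{V,g})^2\big)\le e^{Ct}$.
\item[(ii)] $0\le\bm_0(v;V)-\E\,\bm_g(v;V)\le C\chi^2n^{-1/8}$ for $v\in V$.
\item[(iii)] For any event, its $\bP^{-/+}_V$-probabilities with field $g$ and with field $0$ differ by at most $C\chi$ in $L^1(\P)$.
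\end{enumerate}
\end{lem}

Put $\ell=\lceil c_0\ls\rceil$ and $\kappa=\eps\ell^{7/8}$, where $c_0\in(0,1)$ is a small constant. Then $\ell\asymp\ls$ and $\kappa\le c_0^{7/8}+\eps_0$. Also $\kappa^{-4/3}\asymp Y$, unless $T>T_c$ and $L<\eps^{-8/7}$.

\begin{defi}
A site $x\in\ell\Z^2$ is \textbf{good} if, with $W=\La_{12\ell}(x)$, an open circuit in $\La_{6\ell}(x)\setminus\La_{3\ell}(x)$ surrounds $x$ with $\bP^{-/+}_W$-probability at least $c_1$, and
\[
\bm_g(x;W)\ge c_1\ell^{-1/8},\qquad\sum_{v\in\La_\ell(x)}\bm_g(v;W)\ge c_1\ell^{15/8}.
\]
\end{defi}

\begin{prop}\label{good}
For a suitable constant $c_1>0$, a site is good with probability at least $1-C\kappa$. The constants $c_1$ and $C$ do not depend on $c_0$.
\end{prop}

Goodness has a finite range of dependence. We fix $c_0$ and $\eps_0$ so small that Lemma~\ref{animal} applies with $\eta=1/2$, and that the good sites dominate a Bernoulli field of density $1/2$ by \cite{LSS}.

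\begin{proof}[Proof of the lower bound in Theorem~\ref{thm1}]
For $N\le\ell$, use Lemma~\ref{weak}(ii) and (P1), with $c_0$ and $\eps_0$ small. Let $N>\ell$. With probability at least $e^{-CN/\ell}$ the sites $(4i\ell,0)$, $0\le i\le\lceil N/4\ell\rceil$, are all good. Circuits around consecutive sites must intersect. Under $\bP^{+/-}_{\La_{N+30\ell}}$, the origin is connected to a circuit in its own annulus with probability at least $c_1^2\ell^{-1/8}$. By FKG and CBC, $\bm_g(o;\La_N)\ge\bP^{+/-}_{\La_{N+30\ell}}(o\lra\La_N^c)\ge c\ell^{-1/8}e^{-CN/\ell}$.
\end{proof}

\subsection{The upper bound}
Let $r_k=2^k\ell$. The \textbf{cost} and the \textbf{mass} at scale $k$ are
\[
\cT_k=\cT(\La_{r_k},\La_{9r_k}^c),\qquad\cM_k=4^{-k}\ell^{-15/8}\sum_{v\in\La_{r_k}}\bm_g(v;\La_{2r_k}).
\]
Their translates are denoted by $\cT_k(z)$ and $\cM_k(z)$. Lemma~\ref{barrier} gives $\cT_k\le C2^k$.

Let $r=r_k$ and $M_\star=\sum_{v\in\La_r}\bm_g(v;\La_{9r})$. Add $t$ to the field on $\La_r$. The derivative of $\log(Z^+_{\La_{9r}}/Z^-_{\La_{9r}})$ in $t$ is $2M_\star$, so $2\int_{\mathbb R}M_\star\,dt=\cT_k$; this identity is from \cite{AP}. The average of $g$ over $\La_r$ is independent of the other Gaussian coordinates and has density at most $Cr/\eps$. Therefore
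\begin{equation}\label{ap}
\E[M_\star\mid\cT_k]\le Cr\eps^{-1}\cT_k .
\end{equation}

\begin{lem}\label{fs}
There is $\delta_0>0$ such that $\E(1-e^{-\cT_k})\le\delta_0$ implies $m(N)\le C\ell^{-1/8}e^{-cN/r_k}$ for all $N\ge\ell$.
\end{lem}
\begin{proof}
Let $r=r_k$. After its last visit to $\La_{20r}$, an open path from $o$ to $\La_N^c$ passes along a self-avoiding $1$-connected chain of $n\ge N/r-40$ sites $z\in r\Z^2$, and crosses each annulus $\La_{9r}(z)\setminus\La_r(z)\subset\La_N$. There are at most $C8^n$ chains, and each contains $n/400$ sites with separated annuli. CBC and independence give $m(N)\le C\,m(\ell)(8\delta_0^{1/400})^n$. Finally $m(\ell)\le C\ell^{-1/8}$ by \eqref{dss} and (P1).
\end{proof}

Let $\delta\le\delta_0/4$ be the small constant fixed after Lemma~\ref{cover}, and let $\delta'=\delta/240$.

\begin{defi}
A triple $(k,q,M)$ is \textbf{admissible} if $M>0$, $q2^k\ge1$, $\P(\cT_k>q2^k)\le\delta$ and $\P(\cM_k\ge M)\ge\delta'$.

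A \textbf{slit} at scale $j$ is a dual path in $\La_{4r_j}$ whose endpoints $x,y$ satisfy $|x-y|\ge r_j$. Let $\mathbf p_j$ be the $\bP^{+/-}_{\La_{4r_j}}$-probability that a slit exists, and let $p_j=\E\,\mathbf p_j$.
\end{defi}

\begin{prop}\label{run}
There is $p_\star>0$ such that the following holds. If $(k,q,M)$ is admissible and $\rho=q/(\kappa M)$, then $p_j>p_\star$ for some $j$ with
\[
k\le j\le k+C\rho^{4/3}+C\log^2(2+k+\rho).
\]
\end{prop}

For a path $\pi$, let $\tau(\pi)$ be the maximal number of non-overlapping portions of $\pi$ of diameter larger than $8\ell$. It is superadditive under concatenation. A concatenation of $t$ paths of diameter at most $8\ell$ has $\tau\le t$.

\begin{defi}
Let $\eta_1\in(0,1/4)$ be the constant fixed in Proposition~\ref{tort}. We say that \textbf{rate $\lambda$ holds from $R_0$} if for every integer $R\ge R_0$ the following event has $\E\bP^{+/-}_{\La_{2R}}$-probability at least $1-\exp(-\sqrt{R/R_0})$: every open path $\pi$ in $\La_R$, with endpoints $x,y$, satisfies $\tau(\pi)\ge\frac\lambda\ell(|x-y|-\eta_1R)$.
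\end{defi}

\begin{prop}\label{tort}
There are constants $\eta_1,\alpha,K>0$ such that rate $1/13$ holds from $K\ell$, and the following is true. If rate $\lambda$ holds from $R_0\ge\ell$, $r_j\ge KR_0$ and $p_j>p_\star$, then rate $(1+\alpha)\lambda$ holds from $Kr_j$.
\end{prop}

\begin{prop}\label{price}
Suppose that rate $\lambda\ge1/13$ holds from $R_0\ge\ell$, and let $r_k\ge KR_0$. Put $\zeta=C\exp(-c\sqrt{r_k/R_0})$ and $X=C\lambda^{-1}2^k\sum_z\cM_k(z)$, summed over the $120$ sites $z\in r_k\Z^2$ with $4r_k\le\|z\|\le6r_k$. With $\P$-probability at least $1-\zeta$,
\[
\cT_k\le C(1+X)\qquad\text{and}\qquad1-e^{-\cT_k}\le X+\zeta .
\]
\end{prop}

These three propositions are proved in Section~\ref{sec:ingr}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm1}]
For $N\le\ell$ use \eqref{dss} and (P1). If $T>T_c$ and $L<\eps^{-8/7}$, use \eqref{dss} and (P3). In all other cases it suffices to verify the hypothesis of Lemma~\ref{fs} at some $k\le C\kappa^{-4/3}$.

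\emph{Step 1: increasing the rate.} Suppose that rate $\lambda$ holds from $R_0$. Take the first $k$ with $r_k\ge KR_0$, where $K$ is so large that $\zeta\le\delta/2$. Choose $M$ with $\P(\cM_k>M)\le\delta'\le\P(\cM_k\ge M)$. With probability at least $1-\delta$, the conclusions of Proposition~\ref{price} hold and $X\le X_0$, where $X_0=120C\lambda^{-1}2^kM$.

If $X_0\le\delta$, then $\E(1-e^{-\cT_k})\le3\delta\le\delta_0$ and we stop. Otherwise $(k,q,M)$ is admissible with $q=CM/\lambda$. Propositions~\ref{run} and~\ref{tort} then give rate $(1+\alpha)\lambda$ from a larger scale.

Start with $\lambda=1/13$ and iterate. The successive values $k_s$ of $k$ satisfy $k_0\le C$ and
\[
k_{s+1}\le k_s+C\kappa^{-4/3}(1+\alpha)^{-4s/3}+C\log^2(k_s+2/\kappa).
\]
Let $C_\star$ be a large constant. After at most $C\log(2/\kappa)$ iterations we have either stopped or reached $\kappa\lambda\ge C_\star$. Throughout, $k_s\le C\kappa^{-4/3}$. It remains to treat the case in which rate $\lambda\ge C_\star/\kappa$ holds from $r_{\bar k}/K$, for some $\bar k\le C\kappa^{-4/3}$.

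\emph{Step 2: conclusion.} Put $a_k=2^k\ell^{1/8}m(r_k)$. Then $\E X\le Ca_k/\lambda$. For $k\ge2\bar k$ we have $2^k\zeta\le C$, so Proposition~\ref{price} gives $\E\cT_k\le C+Ca_k/\lambda$. Since $\E M_\star\ge r_k^2\,m(r_{k+4})$, \eqref{ap} yields
\[
a_{k+4}\le\frac C\kappa\,\E\cT_k\le\frac C\kappa+\frac{C}{C_\star}a_k\le\frac C\kappa+\frac{a_k}2 .
\]
As $a_{2\bar k}\le C4^{\bar k}$, we get $a_k\le C/\kappa$ at $k=10\bar k$. At this scale $\E(1-e^{-\cT_k})\le C/C_\star+2\zeta$, which is at most $\delta_0$ for large $C_\star$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $T\le T_c$ we have $m_0(N)\ge cN^{-1/8}$. Let $R=\ls e^{C'Y}$ with $C'$ large. For $N\ge R\log2$, Theorem~\ref{thm1} gives $m(N)\le m_0(N)e^{-N/R}$. For smaller $N$ we use $m\le m_0$. Hence $\psi_{\exp}\le R$. By definition $\psi_\star\le3\psi_{\exp}$, and Theorem~\ref{thm2} with $\theta=1/3$ bounds $\psi_\star$ from below.
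\end{proof}

\section{RSW for the disagreement percolation}\label{sec:rsw}

\begin{proof}[Proof of Lemma~\ref{weak}]
Let $a$ and $\Sigma$ be the mean vector and the covariance matrix of $\mu^+_{V,g}$, so that $\partial a_v/\partial g_u=\Sigma_{uv}$. By \eqref{dss} and (P1), for every field and boundary condition,
\[
0\le\Sigma_{uv}\le C(1+|u-v|)^{-1/4}.
\]
Hence $\|\Sigma\|_{\rm op}\le Cn^{7/4}$ and $\sum_u\Sigma_{uv}^2\le Cn^{3/2}$.

(i) By symmetry and \eqref{dss}, $0\le\E a_v=\E\,\bm_g(v;V)\le C\dist(v,V^c)^{-1/8}$. The Gaussian Poincar\'e inequality gives $\Var a_v\le C\eps^2n^{3/2}\le Cn^{-1/4}$. Thus $\E|a|^2\le Cn^{7/4}$. As a function of the underlying standard Gaussians, $|a|$ is Lipschitz with constant $C\eps n^{7/4}\le Cn^{7/8}$. Gaussian concentration gives $\E\exp(c|a|^2n^{-7/4})\le2$, and Jensen's inequality gives (i). The minus boundary condition is symmetric.

(ii) We have $\partial^2a_v/\partial g_u^2=-2\Sigma_{uv}a_u$. Gaussian integration by parts and Cauchy--Schwarz give
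\[
\Big|\frac d{dt}\E\,a_v(\sqrt t\,g)\Big|=\beta^2\eps^2\Big|\E\sum_u\Sigma_{uv}a_u\Big|\le C\eps^2n^{3/4}n^{7/8}=C\chi^2n^{-1/8}\qquad(0<t\le1).
\]

(iii) Let $F(g)$ be the probability of the event $E$. Let $a,a'$ and $\Sigma,\Sigma'$ now be the means and covariances of the two copies. Then $\nabla F=\Cov(1_E,\sigma+\sigma')$, so $|\nabla F|^2\le\|\Sigma\|_{\rm op}+\|\Sigma'\|_{\rm op}$ and $\Var F\le C\chi^2$. The Laplacian of $F$ is the covariance of $1_E$ with
\[
|\sigma-a+\sigma'-a'|^2=\text{const}-2a\cdot\sigma-2a'\cdot\sigma'+2(\sigma-a)\cdot(\sigma'-a').
\]
The variance of this variable is at most $Cn^{7/4}(|a|^2+|a'|^2)+C\operatorname{tr}(\Sigma\Sigma')$, and $\operatorname{tr}(\Sigma\Sigma')\le Cn^{7/2}$. So $\E|\Delta F|\le Cn^{7/4}$ along the interpolation in (ii), and $|\E F-F(0)|\le C\chi^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
By \eqref{dss}, $\bm_0-\bm_g\ge0$. The two conditions on $\bm_g$ therefore follow from Lemma~\ref{weak}(ii), (P1) and Markov's inequality. By Lemma~\ref{weak}(iii), it remains to bound the circuit probability from below at zero field. For bounded $\ell$ this is trivial.

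Let $n\le6\ell$, and let $F(\xi_1,\xi_2)$ be the logarithm of the partition function of $\La_{2n}\setminus\La_n$ with inner and outer conditions $\xi_1,\xi_2$. By FKG it is supermodular. Hence
\[
0\le F(\xi_1,\xi_2)-F(\xi_1,-)-F(-,\xi_2)+F(-,-)\le\cT(\La_n,\La_{2n}^c)\le C .
\]
It follows that changing the boundary conditions outside $\La_{2n}$ changes the probability of any event in $\La_n$ by at most a constant factor. Call this property $(*)$.

Let $E$ be the event that an open path inside $\La_{2\ell}\setminus\La_\ell$ joins its inner and outer layers. By CBC, $m_0(4\ell)\le m_0(\ell)\,\bP^{+/-}_{\La_{4\ell}}(E)$, so $\bP^{+/-}_{\La_{4\ell}}(E)\ge c$ by (P1). By $(*)$ the same holds for the infinite-volume limit $\bP^{+/-}_{\Z^2}$. Under this measure, some rectangle of size comparable to $\ell$ is therefore crossed in the short direction with probability at least $c$.

The measure $\bP^{+/-}_{\Z^2}$ is positively associated and invariant under the symmetries of $\Z^2$. For any such bond percolation, \cite[Theorem 1]{KT} bounds the probability of crossing a rectangle in the long direction from below by a homeomorphism of $[0,1]$, depending only on the aspect ratio, applied to the probability for the short direction. With FKG, this gives a circuit in $\La_{6\ell}\setminus\La_{3\ell}$ with probability at least $c$. Property $(*)$ transfers the bound to $\bP^{-/+}_{\La_{12\ell}}$.
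\end{proof}

\section{Proof ingredients of Theorem~\ref{thm1}}\label{sec:ingr}

We first locate the endpoints of slits. Fix $\upsilon\in(0,1/100)$ and let $r=r_j$ be large. By the pigeonhole principle there are $x,y\in[-5r,5r]^2$ with $|x-y|\ge r/2$ such that
\begin{equation}\label{slit}
\E\bP^{+/-}_{\La_{4r}}\big(\text{a dual path joins the squares of half-side }\upsilon r\text{ around }x\text{ and }y\big)\ge c_\upsilon p_j .
\end{equation}
The same holds after a quarter turn. So, for any prescribed unit vector $e$, we may assume that $(y-x)\cdot e\ge r/3$.

\subsection{Tortuosity: proof of Proposition~\ref{tort}}
A path with endpoints $x,y$ always has $\tau\ge|x-y|/(13\ell)-1$. This gives the first claim.

For the second claim, let $r=r_j$ and $R=K_1r$. Call $z\in R\Z^2$ \emph{regular} if the event defining rate $\lambda$ holds in $\La_{3R}(z)$. Call it \emph{winding} if every open path in $\La_{3R}(z)$ with endpoints $u,v$, $R\le|u-v|\le R+1$, reaches Euclidean distance $r/200$ from the segment $[u,v]$. Both events are decreasing.

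To bound the probability that $z$ is not winding, approximate $u$ and $v$ within $r/200$ by points of a grid. This leaves $CK_1^4$ segments. Along the middle half of each one, place $cK_1$ separated translates of the event \eqref{slit}, with $\upsilon=10^{-3}$, with $e$ normal to the segment and with $(x+y)/2$ within distance $1$ of it. Each of these events blocks the $r/100$-neighbourhood of the segment. By CBC and independence, $z$ fails to be winding with $\E\bP^{+/-}_{\La_{6R}(z)}$-probability at most $CK_1^4(1-cp_\star)^{cK_1}$. Fix $K_1$ so that this is small enough for Lemma~\ref{animal} with $\eta=1/16$.

A point $w$ at distance at least $r/200$ from $[u,v]$ satisfies $|u-w|+|w-v|\ge(1+6\alpha)R$, for some $\alpha=\alpha(K_1)\in(0,1)$. Put $\eta_1=\alpha/7$. A site is irregular with probability at most $e^{-\sqrt K}$. Take $K$ so large that Lemma~\ref{animal} applies to irregular sites with $\eta=\eta_1/4$.

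Let $R'\ge Kr$, and let $\pi$ be an open path in $\La_{R'}$ from $x$ to $y$ with $|x-y|\ge\eta_1R'$. Put $x_0=x$. As long as $|y-x_t|\ge R$, let $x_{t+1}$ be the vertex that follows the last visit of $\pi$ to the open Euclidean ball of radius $R$ around $x_t$. We obtain $n\ge|x-y|/(R+1)-1$ steps, and the points $x_t$ are at mutual Euclidean distances at least $R$. The sites of $R\Z^2$ nearest to the $x_t$ form a $2$-connected set, and each is used at most four times.

Apply Lemma~\ref{animal} at every starting site, under $\E\bP^{+/-}_{\La_{2R'}}$. Outside an event of probability
\[
C(R'/R)^2e^{-c\eta_1R'/R}\le\exp(-\sqrt{R'/(Kr)}),
\]
for every such $\pi$ at most $\eta_1n$ steps have irregular sites and at most $n/4$ steps have non-winding sites.

Let $\pi_t$ be the portion of $\pi$ from $x_t$ to its first exit from the ball. These portions do not overlap. If the site of $x_t$ is regular, then $\tau(\pi_t)\ge\frac\lambda\ell R(1-3\eta_1)$. If it is also winding, splitting $\pi_t$ at the point $w$ gives $\tau(\pi_t)\ge\frac\lambda\ell R(1+6\alpha-6\eta_1)$. Hence, for large $K$,
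\[
\tau(\pi)\ge\frac\lambda\ell\,nR\,(1-7\eta_1+3\alpha)\ge\frac{(1+\alpha)\lambda}\ell\,(|x-y|-\eta_1R').\tag*{\qed}
\]

\subsection{Cost and mass: proof of Proposition~\ref{price}}
Write $r=r_k$, $V=\La_{9r}\setminus\La_r$ and $\bP=\bP^{+/-}_V$. We explore the cluster of $\La_{9r}^c$ in layers and cut it at a small layer, in the manner of the non-anticipatory sets of \cite{AHP}.

\emph{Step 1: the layers.} Let $O=\La_{6r}^c$. The \emph{closure} of a set is obtained by following from it all open paths whose vertices, except possibly the last, lie in $O$. Let $D_0$ be the closure of $\La_{9r}^c$. To obtain $D_t$, add to $D_{t-1}$ all vertices connected within $\La_{4\ell}(u)$ to some $u\in D_{t-1}\setminus O$, and take the closure.

Call the vertices of $D_t\setminus(D_{t-1}\cup O)$ \emph{active} at time $t$. At all other vertices of $D_t$, every edge has been revealed. Let $n_t$ be the number of $x\in\ell\Z^2$ such that $\La_\ell(x)$ contains an active vertex.

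Let $\cH$ be the event defining rate $\lambda$, required in all boxes $\La_r(z)$ with $z\in r\Z^2$ and $\|z\|=5r$. On $\cH$, every open path from $\La_{6r}\setminus\La_{6r-1}$ to $\La_{4r}$ has $\tau\ge\lambda2^k/4$. Therefore $D_t\cap\La_{4r}=\emptyset$ for $t\le t_\star:=\lfloor\lambda2^k/5\rfloor$.

With $\P$-probability at least $1-\zeta$, the field has the following two properties, by Markov's inequality and Lemma~\ref{animal}. First, $\bP(\cH^c)\le\zeta\le1/4$. Second, in every $1$-connected subset of $\ell\Z^2\cap\La_{9r}$ with at least $2^{k-1}$ sites, at least half of the sites are good. Fix such a field.

\emph{Step 2: the total size of the layers.} Call $x\in\ell\Z^2$ \emph{touched} if $\La_{3\ell}(x)\lra V^c$. Let $J_x$ be the number of crossing clusters of the configuration restricted to the edges meeting $W=\La_{2\ell}(x)\setminus\La_\ell(x)$.

Condition on the spins off $W$ and on the edges not meeting $W$. This determines whether $x$ is touched. Now reveal the clusters of the boundary vertices of $W$ one at a time. By Lemmas~\ref{explore} and~\ref{barrier} and CBC, at each stage the conditional probability that another crossing exists is at most $1-c$. So the conditional mean of $J_x$ is at most $C$.

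A vertex of $\La_\ell(x)\cap D_t$ is connected within $\La_{2\ell+1}(x)$ to one of these crossing clusters. Two vertices attached to the same cluster can only be active at times that differ by at most one. Hence $x$ is counted by at most $2J_x$ of the numbers $n_t$, and only if it is touched.

On $\cH$, only sites with $4r-\ell\le\|x\|\le6r+\ell$ are counted up to time $t_\star$. Let $S=\{x\in\ell\Z^2:3r+\ell\le\|x\|\le7r-\ell\}$. Each touched site in the first range belongs to a $1$-connected component of touched sites of $S$ with at least $2^{k-1}$ elements. At least half of that component is good. Thus
\[
\mathbf E\Big[1_\cH\sum_{t=1}^{t_\star}n_t\Big]\le C\sum_{x\in S\text{ good}}\bP(x\text{ is touched}).
\]

Let $x$ be good. By FKG and CBC, the annulus $\La_{6\ell}(x)\setminus\La_{3\ell}(x)$ contains an open circuit connected to $V^c$ with probability at least $c_1\bP(x\text{ is touched})$. Conditioning on the outermost circuit gives
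\[
\sum_{v\in\La_\ell(x)}\bm_g(v;V)\ge c_1^2\ell^{15/8}\,\bP(x\text{ is touched}).
\]
Each such $v$ lies in $\La_r(z)$ for one of the $120$ sites $z$, and $\La_{2r}(z)\subset V$. Summing over $x$, we obtain $\mathbf E[1_\cH\sum_{t\le t_\star}n_t]\le t_\star X$.

\emph{Step 3: the two bounds.} If $\cH$ holds and $V$ is crossed, then $n_t\ge1$ for all $1\le t\le t_\star$. Hence $1-e^{-\cT_k}\le X+\zeta$.

By Markov's inequality, with probability at least $1/2$ there is a time $t\le t_\star$ with $n_t\le4X$ and $D_t\cap\La_{4r}=\emptyset$. Stop at the first such time. Any crossing must then join an active vertex to $\La_r$ through unrevealed edges. By Lemmas~\ref{explore} and~\ref{barrier}, there is no such connection with conditional probability at least $e^{-Cn_t}$. So $e^{-\cT_k}\ge\frac12e^{-CX}$.\qed

\subsection{Passing to larger scales}
We now turn to Proposition~\ref{run}. Let $\delta_1=\delta'/64$. Call an interval $[k,k']$ of scales \textbf{quiet} if $\sum_{j=k}^{k'}p_j\le\delta_1$.

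\begin{lem}\label{mass}
Let $(k,q,M)$ be admissible and let $[k,k']$ be quiet. Let $S\subset5r_k\Z^2$ have at least $K$ elements, and suppose that $\La_{r_k}(z)\subset V\subset\La_{4r_{k'}}(z)$ for all $z\in S$. Then, with probability at least $3/4$,
\[
\sum_{z\in S}\ \sum_{v\in\La_{r_k}(z)}\bm_g(v;V)\ge cM\ell^{-1/8}r_k^2|S|.
\]
In particular, there is $c_2\in(0,1)$ such that $\P(\cM_{k'}\ge c_2M)\ge3/4$ when $k'\ge k+K$.
\end{lem}
\begin{proof}
If there is no slit at scale $j$, then $\La_{2r_j}\setminus\La_{r_j}$ contains an open circuit connected to $\La_{4r_j}^c$. Conditioning on the outermost circuit gives $\bm_g(v;\La_{4r_j})\ge(1-\mathbf p_j)\,\bm_g(v;\La_{2r_j})$ for $v\in\La_{r_j}$. Translating and iterating, we get for $v\in\La_{r_k}(z)$
\[
\bm_g(v;V)\ge\Big(1-\sum_{j=k}^{k'}\mathbf p_j(z)\Big)\,\bm_g(v;\La_{2r_k}(z)).
\]
The variables $\cM_k(z)$, $z\in S$, are independent. With probability at least $7/8$, at least $\delta'|S|/2$ of them are $M$ or larger. By Markov's inequality, with probability at least $7/8$, at most $\delta'|S|/4$ sites have $\sum_j\mathbf p_j(z)>1/2$. This proves the first claim. For the second, take $V=\La_{2r_{k'}}$ and $S=5r_k\Z^2\cap\La_{r_{k'}/2}$.
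\end{proof}

For $\Gamma\subset\mathbb R^2$, let $\cN_k(\Gamma)$ be the number of $z\in r_k\Z^2$ such that $z+[-r_k,r_k]^2$ meets $\Gamma$.

\begin{lem}\label{cover}
There is $\eta_2>0$ such that for each $\eta\le\eta_2$ some $\delta(\eta)>0$ has the following property. Suppose that $\P(\cT_k>q2^k)\le\delta(\eta)$, and let $j\ge k+K$ and $N=r_j$. With probability at least $1-\exp(-2^{j-k})$, the following holds.

Let $\gamma\subset\{4N\le\|v\|\le6N\}$ be any connected union of segments that contains $(5N,5N)$, with diameter at least $N$ and length at most $10^4N$. Then for every $\Gamma\subset\gamma$,
\[
\bP^{+/-}_{\La_{9N}\setminus\La_N}(\text{no open crossing meets }\Gamma)\ge\exp\big(-q2^k(\cN_k(\Gamma)+C\eta2^{j-k})\big).
\]
\end{lem}
\begin{proof}
Call $z\in r_k\Z^2$ \emph{expensive} if $\cT_k(z)>q2^k$, and \emph{cheap} otherwise. The sites counted by $\cN_k(\gamma)$ form a $1$-connected set of size between $2^{j-k}$ and $C2^{j-k}$. Add to it all $1$-connected clusters of expensive sites that meet it. On the event of Lemma~\ref{animal}, these clusters have total size at most $C\eta2^{j-k}$. For small $\eta$ they stay within distance $N$ of $\gamma$.

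Let $S$ consist of the cheap sites counted by $\cN_k(\Gamma)$ and the cheap sites adjacent to these clusters. A crossing that meets $\Gamma$ must visit $\La_{r_k}(z)$ for some $z\in S$, and so must cross $\La_{9r_k}(z)\setminus\La_{r_k}(z)$. By CBC and FKG, none of these annuli is crossed with probability at least $\exp(-q2^k|S|)$.
\end{proof}

We fix $\delta=\min\{\delta_0/4,\delta(\eta_2)\}$. Take for $\Gamma=\gamma$ the boundary of $[-5N,5N]^2$. We find that, for admissible $(k,q,M)$,
\begin{equation}\label{tail}
\P(\cT_j>C_1q2^j)\le\exp(-2^{j-k})\qquad\text{for all }j\ge k+K .
\end{equation}

\subsection{The gain from the field}

\begin{lem}\label{step}
Let $V=(\sP\cup\sQ)^c$ be finite, and let $S\subset V$ be non-adjacent to $\sP\cup\sQ$. Suppose that $\sum_{v\in S}\bm_g(v;V)\ge w$ with probability at least $3/4$. Then
\[
\max\{\E\cT(\sP\cup S,\sQ),\ \E\cT(\sP,\sQ\cup S)\}\ge\E\cT(\sP,\sQ)+c\,\eps\,w\,|S|^{-1/2}.
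\]
\end{lem}
\begin{proof}
The symmetry $g\to-g$ gives $\E\cT=2\E\log(Z^{++}/Z^{+-})=2\E\log(Z^{--}/Z^{+-})$. The two increments are therefore $2\E U_1$ and $2\E U_2$, where
\[
U_1=\log\frac{\mu^{++}(\sigma\equiv1\text{ on }S)}{\mu^{+-}(\sigma\equiv1\text{ on }S)},\qquad U_2=\log\frac{\mu^{--}(\sigma\equiv-1\text{ on }S)}{\mu^{+-}(\sigma\equiv-1\text{ on }S)}.
\]
Both variables are nonnegative by FKG. Let $t$ be the average of $g$ over $S$, whose standard deviation is $\varsigma=\beta\eps|S|^{-1/2}$, and freeze the other Gaussian coordinates. Then
\[
-\partial_tU_1=\sum_{v\in S}(\langle\sigma_v\rangle^{++}-\langle\sigma_v\rangle^{+-})\ge0,\qquad\partial_tU_2=\sum_{v\in S}(\langle\sigma_v\rangle^{+-}-\langle\sigma_v\rangle^{--})\ge0 .
\]
These two expressions add up to $2\sum_{v\in S}\bm_g(v;V)$. On the event $t\le-2\varsigma$ we have $U_1\ge\int_{-2\varsigma}^{2\varsigma}|\partial_tU_1|$, and on the event $t\ge2\varsigma$ the same holds for $U_2$. The density of $t$ is at most $1/\varsigma$. Hence
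\[
\E(U_1+U_2)\ge c\varsigma\,\E\Big[\sum_{v\in S}\bm_g(v;V);\ |t|\le2\varsigma\Big]\ge c\varsigma w .\qedhere
\]
\end{proof}

\begin{lem}\label{greedy}
Let $(k,q,M)$ be admissible, let $\rho=q/(\kappa M)$, and let $[k,k']$ be quiet. Then
\[
k'-k\le C\rho^{4/3}+C\log(k+2).
\]
Moreover, $\rho\ge c$ if $k'\ge k+K$.
\end{lem}
\begin{proof}
For the second claim, let $r=r_{k'-2}$. By Lemma~\ref{mass} with $V=\La_{9r}$ and by \eqref{tail}, with probability at least $1/2$ we have both $M_\star\ge cM\ell^{-1/8}r^2$ and $\cT_{k'-2}\le Cqr/\ell$. Then \eqref{ap} gives $\kappa M\le Cq$.

For the first claim, put $j=k+K+\lceil\log_2(k+2)\rceil$. Since $\cT_j\le C2^j$ and $q\ge2^{-k}$, \eqref{tail} gives $\E\cT_j\le Cq2^j$. Let $N=r_{k'}/8$, and let $n$ be the largest integer with $Kn16^nr_j\le N$. We may assume $n\ge1$. It suffices to show that $n\le C\rho^{4/3}$.

We construct deterministic functions $f_0,\dots,f_n$ on $[0,N]$, and at the same time enlarge the sets $\sP=\La_N$ and $\sQ=\La_{9N}^c$. Start with $f_0\equiv5N$. At level $i<n$, divide $[0,N]$ into intervals $J$ of length $w_i=16^{-i}N$. The function $f_i$ is affine on each of them. Let $S_J$ be the set of lattice points over the middle half of $J$ within vertical distance $w_i/(16\sqrt n)$ of the graph of $f_i$.

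Treat the intervals one at a time. Add $S_J$ to $\sP$ or to $\sQ$, whichever makes $\E\cT(\sP,\sQ)$ larger. On $J$, put
\[
f_{i+1}=f_i\pm n^{-1/2}\dist(\cdot,\partial J),
\]
with the plus sign if $S_J$ was added to $\sP$ and the minus sign otherwise.

The graph of $f_{i+1}$ passes at vertical distance at least $3w_i/(16\sqrt n)$ from $S_J$. All later graphs and later sets lie within vertical distance $w_i/(16\sqrt n)$ of it, and all slopes are at most $\sqrt n$. By the choice of $n$, the sets $S_J$ are therefore pairwise non-adjacent and at distance at least $12r_j$ from the graph of $f_n$. Those in $\sP$ lie below this graph and those in $\sQ$ lie above it. The derivatives $f_{i+1}'-f_i'$ are orthogonal in $L^2$, so $\int(f_n')^2=N$ and the graph has length at most $2N$.

Insert this graph into the top side of the boundary of $[-5N,5N]^2$. The resulting closed curve separates the final $\sP$ from the final $\sQ$. Cover it by $CN/r_j$ boxes $\La_{r_j}(z)$. By CBC and FKG, the final sets satisfy
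\[
\E\cT(\sP,\sQ)\le C(N/r_j)\,\E\cT_j\le CqN/\ell .
\]

On the other hand, $|S_J|\asymp w_i^2/\sqrt n$, and $S_J$ contains at least $c|S_J|/r_k^2\ge K$ boxes $\La_{r_k}(z)$ with $z\in5r_k\Z^2$. At each stage $V\subset\La_{9N}\subset\La_{4r_{k'}}(z)$. By Lemmas~\ref{mass} and~\ref{step}, adding $S_J$ increases $\E\cT$ by at least
\[
c\,\eps M\ell^{-1/8}|S_J|^{1/2}\ge c\,\kappa Mn^{-1/4}w_i/\ell .
\]
Summing over all intervals and levels gives $c\kappa Mn^{3/4}N/\ell\le CqN/\ell$, as required.
\end{proof}

\subsection{The gain from rare slits}

\begin{lem}\label{steer}
For each $f\in(0,1)$ there is $p_\star>0$ such that the following holds. Let $(k,q,M)$ be admissible. Suppose that $p_j\le p_\star$ for $k\le j\le k'$ and that $\sum_{j=k}^{k'}p_j\ge\delta_1/2$. Then $\P(\cT_{k'}>fq2^{k'})\le\delta$.
\end{lem}
\begin{proof}
We choose $\eta\le\eta_2$ small in terms of $f$, and then $p_\star$ small in terms of $\eta$. Note that $k'-k\ge\delta_1/(2p_\star)-1$ is large. By \eqref{tail} there is $k_1=k+K(\eta)$ with $\P(\cT_{k_1}>C_1q2^{k_1})\le\delta(\eta)$. Let $N=r_{k'}$.

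\emph{Step 1: selecting scales.} Put $u_j=\lceil\log_2(1/p_j)\rceil$ and $I_j=[j-5u_j,j+5u_j]$. Discard those $j$ for which $I_j\not\subset[k_1,k']$. Their $p_j$ sum to at most $Cp_\star(K(\eta)+\log(1/p_\star))\le\delta_1/4$.

Go through the other scales in order of increasing $u_j$, and select $j$ if $I_j$ is disjoint from the intervals already selected. Each remaining $j'$ has a selected $j$ with $u_j\le u_{j'}$ and $|j-j'|\le10u_{j'}$. Thus $p_{j'}\le2^{1-\max\{u_j,|j-j'|/10\}}$, and the $p_{j'}$ assigned to a given $j$ sum to at most $Cu_jp_j$. It follows that the selected scales $j_1<\dots<j_s$ satisfy
\begin{equation}\label{big}
\sum_{i=1}^sp_{j_i}^{3/4}\ge c\,\delta_1p_\star^{-1/5}.
\end{equation}
Let $R_i=r_{j_i}p_{j_i}^{-3/4}$. Since the intervals are disjoint, $R_{i-1}\le r_{j_i}p_{j_i}^5$. Also $R_s\le p_\star^4N$ and $r_{j_1}\ge p_\star^{-5}r_{k_1}$.

\emph{Step 2: steering a segment.} We define recursively the \emph{level-$i$ replacement} of a segment $J$ of length at least $R_i$. It is a finite family of segments and boundaries of squares, with total length $X_i(J)$. At level $0$ nothing is changed.

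At level $i$, write $r=r_{j_i}$ and $p=p_{j_i}$. Cut $J$ into pieces $[a,b]$ of length between $R_i$ and $2R_i$. Take $x,y$ as in \eqref{slit}, with $\upsilon=\eta/200$ and with $e$ the direction of $b-a$.

The \emph{candidates} of a piece are the sites of $10r\Z^2$ in the rectangle centered at its midpoint, with length $R_i/4$ along $e$ and width $rp^{-1/3}$. Their number is of order $p^{-13/12}$. A candidate $z$ is \emph{usable} if the translate by $z$ of the event in \eqref{slit} has $\bP^{+/-}_{\La_{4r}(z)}$-probability at least $c_\upsilon p/2$. This depends only on the field. It happens independently for different $z$, with probability at least $c_\upsilon p/2$. So a usable candidate exists with probability at least $1/2$.

If there is one, take the first. Replace $[a,b]$ by the segments $[a,z+x]$ and $[z+y,b]$, together with the boundaries of the two squares of half-side $\upsilon r$ around $z+x$ and $z+y$. We say that a slit has been \emph{used}. The two segments have total length at most
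\[
|a-b|-r/3+C(rp^{-1/3})^2/R_i\le|a-b|-r/4,
\]
and the squares have total length $16\upsilon r$. If there is no usable candidate, keep $[a,b]$. In both cases, apply the level-$(i-1)$ replacement to the resulting segments. Squares are never modified.

Each use of a slit lowers the total length by at least $r/5$, so $X_i(J)\le|J|$. The replacement of a piece stays within distance $R_i$ of it, and depends only on the field within distance $CR_i$. Hence $\Var X_i(J)\le C|J|R_i$.

We claim that $\E X_i(J)\le\vartheta_i|J|$, where $\vartheta_0=1$ and $\vartheta_i=\max\{\eta,(1-p_{j_i}^{3/4}/40)\vartheta_{i-1}\}$. For a given piece, at most $p^{-2}$ deterministic segments can be passed to level $i-1$. Let $\Delta$ be the maximum of $|X_{i-1}-\E X_{i-1}|$ over them. Then $\Delta=0$ if $i=1$, and otherwise $\E\Delta\le C(p^{-2}R_iR_{i-1})^{1/2}\le Cpr$. Since $16\upsilon\le0.08\,\vartheta_{i-1}$, the induction hypothesis gives
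\[
\E X_i([a,b])\le\vartheta_{i-1}|a-b|-\tfrac12(0.25-0.08)\vartheta_{i-1}r+2\E\Delta\le\vartheta_{i-1}\big(|a-b|-r/20\big).
\]
This proves the claim. By \eqref{big}, $\vartheta_s=\eta$ when $p_\star$ is small.

\emph{Step 3: the cut.} Let $\Gamma$ be the level-$s$ replacement of the four sides of $[-5N,5N]^2$. With probability at least $1-\delta/2$ its total length is at most $80\eta N/\delta$. All its segments and squares have length at least $r_{k_1}$, so $\cN_{k_1}(\Gamma)\le C\eta\delta^{-1}2^{k'-k_1}$.

Add to $\Gamma$ the chord $[z+x,z+y]$ of each used slit. A chord has length at most $15r$ and saves at least $r/5$. We therefore obtain a connected set $\gamma$ of length at most $10^4N$. By Lemma~\ref{cover} at scale $k_1$, outside a further event of probability $\delta/2$, no open crossing of $\La_{9N}\setminus\La_N$ meets $\Gamma$ with $\bP^{+/-}$-probability at least $\exp(-C\eta\delta^{-1}q2^{k'})$.

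At most $200\cdot2^{k'-j}$ slits are used at scale $j$. By CBC, each of the corresponding dual paths is present with probability at least $e^{-2u_j}$. For selected $j$ we have $j-k\ge5u_j\ge5\log_2(1/p_\star)$. Hence
\[
\sum_{j\text{ selected}}400\,u_j2^{k'-j}\le\eta2^{k'-k}\le\eta q2^{k'}.
\]

Suppose that all these dual paths are present. Each of them meets the boundaries of its two squares. By induction on the level, each piece $[a,b]$ is then replaced by a nearby curve from $a$ to $b$, contained in the union of $\Gamma$ and the dual paths. This union therefore contains a closed curve that winds around $\La_N$, and every open crossing must meet $\Gamma$. All the events involved are decreasing. By FKG, $\cT_{k'}\le C\eta\delta^{-1}q2^{k'}\le fq2^{k'}$.
\end{proof}

\subsection{Proof of Proposition~\ref{run}}
Take $p_\star$ from Lemma~\ref{steer} with $f=c_2/2$. Decrease it so that $\delta_1/(2p_\star)\ge K+\log_2(2/f)$. Let $j_\star\le\infty$ be the first scale $j\ge k$ with $p_j>p_\star$.

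Start from $(k_0,q_0,M_0)=(k,q,M)$. Given an admissible triple $(k_i,q_i,M_i)$, let $k_{i+1}$ be the first $k'<j_\star$ with $\sum_{j=k_i}^{k'}p_j\ge\delta_1/2$, if there is one. Then $[k_i,k_{i+1}]$ is quiet. By Lemmas~\ref{mass} and~\ref{steer}, the triple $(k_{i+1},fq_i,c_2M_i)$ is admissible. Its ratio is $\rho_{i+1}=\rho_i/2$.

By Lemma~\ref{greedy}, $k_{i+1}$ can exist only if $\rho_i\ge c$. So the procedure stops after at most $C\log(2+\rho)$ steps. When it stops at $k_i$, every interval $[k_i,k']$ with $k'<j_\star$ is quiet. Lemma~\ref{greedy} bounds the length of each of our intervals, including the last one, by $C(2^{-i}\rho)^{4/3}+C\log(k_i+2)$. Thus $j_\star$ is finite and
\[
j_\star\le k+C\rho^{4/3}+C\log(2+\rho)\log(2+j_\star).
\]
This implies the claimed bound.\qed

\section{Proof of Theorem~\ref{thm2}}\label{sec:peierls}

\begin{prop}\label{peierls}
For each $\delta_2>0$ there are $\sa\ge1$ and $c>0$ such that the following holds. Let $T<T_c$, $b=2\lceil\sa L\rceil$ and $\chi=\eps b^{7/8}\le c$, and let $10b\le N\le b\exp(c\chi^{-4/3})$. Let $G$ be the event that a circuit of plus spins in $\La_{3b}\setminus\La_b$ surrounds the origin. Then $\E\mu^+_{\La_N,g}(G^c)\le\delta_2$.
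\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm2}]
The upper bound is \eqref{dss}. If $Y$ is at most any given constant $Y_0$, the lower bound follows from Lemma~\ref{weak}(ii) and (P1) by taking $c$ small. So let $Y>Y_0$, with $Y_0$ large. Then $T<T_c$, $\ls=L$, and $\chi\asymp Y^{-3/4}$ is small. For $N\le10b$ we again use Lemma~\ref{weak}(ii).

For larger $N$, let $n=\lceil L\rceil$. On $G$ we condition on the outermost plus circuit, and on $G^c$ we condition on the spins off $\La_n$. By monotonicity,
\[
\langle\sigma_o\rangle^+_{\La_N,g}\ge\langle\sigma_o\rangle^+_{\La_{3b},g}-2\mu^+_{\La_N,g}(G^c)\,\bm_g(o;\La_n).
\]
By \eqref{dss}, $\bm_g(o;\La_n)\le CL^{-1/8}$. Hence Lemma~\ref{weak}(ii) gives
\[
m(N)\ge m_0(3b)-(C(\sa)\chi^2+C\delta_2)L^{-1/8}.
\]
We have $m_0(3b)\ge m_0(N)\ge cL^{-1/8}$ by (P2). It remains to choose $\delta_2$ small and then $Y_0$ large.
\end{proof}

The rest of this section proves Proposition~\ref{peierls}.

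\subsection{Coarse graining}
Let $\phi$ be the pure wired FK-Ising measure on the edges meeting $\La_N$, with all other edges open. Set $g=0$ off $\La_N$, and write $g(\mathcal C)$ for the sum of $g$ over $\mathcal C$. For an event $E$, put
\[
Z_g(E)=\sum_{\omega\in E}\phi(\omega)\,e^{g(\mathcal C_\infty)}\prod_{\mathcal C\text{ finite cluster}}\cosh g(\mathcal C),
\]
where $\mathcal C_\infty$ is the infinite cluster. Let $Z_g$ be the sum over all $\omega$. Then $Z_g=\langle e^{g\cdot\sigma}\rangle^+_{\La_N,0}$, and $Z_g(E)/Z_g$ is the probability of $E$ in the Edwards--Sokal coupling of $\mu^+_{\La_N,g}$.

Let $B_z=bz+[-b/2,b/2)^2$ for $z\in\Z^2$. Call $z$ \emph{bad} if a dual-open path of diameter at least $b$ meets $B_z$. By (P2), given the edges outside $\La_{4b}(bz)$, this has $\phi$-probability at most $\delta_3$. We can make $\delta_3$ as small as we wish by increasing $\sa$.

A \emph{contour} is a $40$-connected set $\Gamma\subset\La_{N/b+3}$ with $\dist(o,\Gamma)\le4|\Gamma|$. There are at most $C^n$ contours of size $n$. Let $E_\Gamma$ be the event that $\Gamma$ is a maximal $40$-connected set of bad sites. If no $E_\Gamma$ occurs, then no dual-open path crosses $\La_{3b}\setminus\La_b$ or surrounds $\La_b$. In that case $\mathcal C_\infty$ contains a circuit in this annulus, and $G$ holds.

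Fix a contour $\Gamma$ of size $n$. Let $R=\bigcup_{z\in\Gamma}\La_{4b}(bz)$. Let $R'$ be the union of the open squares of half-side $21b$ around the points of $b\Gamma$. Let $U$ be the union of the boxes $B_z$ with $\dist(z,\Gamma)\le30$. The sets $R'$ and $U$ are connected.

Let $H_0,H_1,\dots$ be the components of $\mathbb R^2\setminus R'$ that meet $U^c$, with $H_0$ unbounded. Their boundaries are connected, and there are at most $Cn$ of them. A \emph{flip set} of $\Gamma$ is a union of some of the sets $H_i\setminus U$ with $i\ge1$. We write $g^A$ for the field $g$ with its sign reversed on $A$, and $g^\circ$ for $g$ set to zero on $U$.

\begin{lem}\label{flip}
We have $Z_{g^\circ}(E_\Gamma)\le C^n\delta_3^{n/100}\max_AZ_{(g^\circ)^A}$, where $A$ ranges over the flip sets of $\Gamma$.
\end{lem}
\begin{proof}
Let $E'$ be the event that no dual-open path of diameter at least $b$ comes within distance $5b$ of $\partial R'$. It contains $E_\Gamma$, and it depends only on the edges outside $R$.

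On $E'$, every point of $\partial H_i$ is surrounded by an open circuit at distance between $b$ and $3b$. Since $\partial H_i$ is connected, these circuits are all connected to each other outside $R$. Hence the vertices of $H_i\setminus U$ that are connected to $\partial H_i$ lie in a single cluster. The sum $y_i$ of the field over these vertices does not depend on the edges in $R$. Every other cluster that meets $H_i\setminus U$ is contained in $H_i$, and its weight is affected neither by the edges in $R$ nor by flips.

The edges in $R$ do affect which of the distinguished clusters are merged. Average over all flip sets, that is, over independent signs $s_i$ for $i\ge1$. For any set $J$ of positive indices,
\[
\operatorname{avg}_s\cosh\Big(y+\sum_{i\in J}s_iy_i\Big)=\cosh y\prod_{i\in J}\cosh y_i,\qquad\operatorname{avg}_s\exp\Big(y+\sum_{i\in J}s_iy_i\Big)=e^y\prod_{i\in J}\cosh y_i .
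\]
So the distinguished clusters contribute $\prod_{i\ge1}\cosh y_i$, multiplied by $e^{y_0}$ or by $\cosh y_0$. Which of the two factors appears depends on whether $\partial H_0$ is connected to infinity, and this is determined outside $R$.

On $E'$, the averaged weight is thus $\phi(\omega)$ times a function of the edges outside $R$. Given those edges, all sites of $\Gamma$ are bad with $\phi$-probability at most $\delta_3^{n/100}$. Therefore $\sum_AZ_{(g^\circ)^A}(E_\Gamma)\le\delta_3^{n/100}\sum_AZ_{(g^\circ)^A}$. There are at most $C^n$ flip sets, and the empty set is one of them.
\end{proof}

\subsection{Changing the field}
In this subsection the constants may depend on $\sa$. Let $S$ be a union of $s$ boxes $B_z$, and let $g'$ be any field as in Lemma~\ref{weak}(i). In each box, $\langle\sigma_v\rangle^+_{\La_N,g'}$ lies between the means for the plus and minus conditions on that box. Different boxes are independent, so Lemma~\ref{weak}(i) gives
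\begin{equation}\label{grad}
\E\exp\Big(t\beta^2\eps^2\sum_{v\in S}(\langle\sigma_v\rangle^+_{\La_N,g'})^2\Big)\le e^{Ct\chi^2s}\qquad\text{for }0\le t\le c\chi^{-2}.
\end{equation}

\begin{lem}\label{remove}
Let $c_U=\exp(\beta^2\eps^2|U\cap\La_N|/2)$. If $\chi$ is small, then $\E[c_UZ_{g^\circ}/Z_g]\le e^n$.
\end{lem}
\begin{proof}
Keep the field off $U$ fixed. Let the field on $U$ grow from $0$ as a Brownian motion over unit time. By It\^o's formula, $Z_g/(c_UZ_{g^\circ})=\exp(Q_1-\frac12[Q]_1)$ for a martingale $Q$ with
\[
[Q]_1=\beta^2\eps^2\int_0^1\sum_{v\in U\cap\La_N}\langle\sigma_v\rangle_t^2\,dt .
\]
Since $\E\exp(-2Q_1-2[Q]_1)\le1$, Cauchy--Schwarz bounds our expectation by $(\E e^{3[Q]_1})^{1/2}$. By Jensen's inequality in $t$ and \eqref{grad}, this is at most $e^{C\chi^2n}$.
\end{proof}

\begin{lem}\label{chain}
Let $\cG$ be the event that $Z_{g^A}\le e^{|\Gamma|}Z_g$ for every contour $\Gamma$ and every flip set $A$ of $\Gamma$. If $\log(N/b)\le c\chi^{-4/3}$ with $c$ small, then $\P(\cG^c)\le C\chi^{-4/3}\exp(-\chi^{-1/2})$ for small $\chi$.
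\end{lem}
\begin{proof}
Regard flip sets as sets of sites $z$, and put $X_A=\log(Z_{g^A}/Z_g)$. Given the field off $A\triangle A'$, the variables $\log Z_{g^A}$ and $\log Z_{g^{A'}}$ have the same mean. For a function $F$ of standard Gaussians, the Maurey--Pisier inequality \cite[Theorem 2.2]{Pis} states that $\E e^{\lambda(F-\E F)}\le\E e^{\pi^2\lambda^2|\nabla F|^2/8}$. We apply it conditionally to each of the two variables. With Cauchy--Schwarz and \eqref{grad}, this gives
\[
\E e^{\lambda(X_A-X_{A'})}\le e^{C\lambda^2\chi^2|A\triangle A'|}\qquad\text{for }|\lambda|\le c/\chi .
\]
So $X$ has mixed subgaussian--subexponential increments for the metrics $d_2=C\chi|A\triangle A'|^{1/2}$ and $d_1=C\chi1_{A\ne A'}$.

Let $\mathcal A_n$ be the family of flip sets of contours of size at most $n$. By \cite[Theorem 3.5]{Dir}, for $u\ge1$ and with probability at least $1-e^{-u}$,
\[
\max_{A\in\mathcal A_n}|X_A|\le C\big(\gamma_2(\mathcal A_n,d_2)+\gamma_1(\mathcal A_n,d_1)+\sqrt u\operatorname{diam}_{d_2}\mathcal A_n+u\operatorname{diam}_{d_1}\mathcal A_n\big),
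\]
where $\gamma_1,\gamma_2$ are Talagrand's functionals. We have $\gamma_1\le C\chi\log|\mathcal A_n|\le C\chi n$. The two diameters are at most $C\chi n$ and $C\chi$.

Each $A\in\mathcal A_n$ is a disjoint union of simply connected subsets of $\La_{CN/b}$, with total perimeter at most $Cn$. For independent standard Gaussians $\xi_z$, \cite[Proposition 2.2]{DW} gives
\[
\E\max_B\frac{|\sum_{z\in B}\xi_z|}{|\partial B|}\le C(\log(N/b))^{3/4},
\]
where $B$ ranges over all such subsets. By the majorizing measure theorem \cite{Tal}, $\gamma_2\le C\chi n(\log(N/b))^{3/4}$.

With $u=\chi^{-1/2}$, the bound on $\max|X_A|$ is therefore at most $n/2$. Take a union bound over the $C\log(N/b)$ relevant powers of two $n$.
\end{proof}

\subsection{Proof of Proposition~\ref{peierls}}
Let $C_2$ be a large constant. For a contour $\Gamma$ of size $n$, let $\cG_\Gamma$ be the event that $c_UZ_{(g^\circ)^A}\le e^{C_2n}Z_{g^A}$ for all its flip sets $A$. Each $g^A$ has the law of $g$. So Lemma~\ref{remove} gives $\P(\cG_\Gamma^c)\le C^ne^{-C_2n}$.

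On $\cG\cap\cG_\Gamma$ we have $Z_g\ge e^{-(C_2+1)n}c_U\max_AZ_{(g^\circ)^A}$. The weight of each $\omega$ in $Z_g(E_\Gamma)$ is $\phi(\omega)$ times an average of $e^{g\cdot\sigma}$ over spin configurations. Hence $\E[Z_g(E_\Gamma)\mid g^\circ]=c_UZ_{g^\circ}(E_\Gamma)$. By Lemma~\ref{flip},
\[
\E\Big[1_{\cG\cap\cG_\Gamma}\frac{Z_g(E_\Gamma)}{Z_g}\Big]\le e^{(C_2+1)n}\,\E\Big[\frac{Z_{g^\circ}(E_\Gamma)}{\max_AZ_{(g^\circ)^A}}\Big]\le C^ne^{C_2n}\delta_3^{n/100}.
\]
Summing over contours gives
\[
\E\mu^+_{\La_N,g}(G^c)\le\P(\cG^c)+\sum_{n\ge1}C^n\big(e^{-C_2n}+e^{C_2n}\delta_3^{n/100}\big),
\]
where $C$ is an absolute constant. Choose $C_2$ large, then $\delta_3$ small, which fixes $\sa$, and finally $c$ small. By Lemma~\ref{chain}, the right-hand side is then at most $\delta_2$.\qed

\end{document}
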